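\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Complex Langevin dynamics and the cubic scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complex valued heat equation $z_t=\Delta z+z^2+f$ with real white noise is the Langevin equation of the cubic scalar field.
For $\im f>0$ we show that it is ergodic on every finite lattice and that its averages equal the complex path integral.
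We deduce a Lee--Yang theorem and the thermodynamic limit in every dimension.
In dimensions two and three we construct non-Gaussian continuum limits in infinite volume, at every coupling.
\end{abstract}

\section{Introduction}
We consider the stochastic semilinear heat equation
\begin{equation}\label{eq}
 dz=(\Delta z+z^2+f)\,dt+\sqrt2\,dW
\end{equation}
on the periodic lattice $\Lambda=\eps\Z^d/L\Z^d$, where $0<\eps\le1\le L$ and $L/\eps$ is an integer.
Here $\Delta$ is the nearest neighbour Laplacian, the unknown $z$ and the source $f$ are complex valued, and the $W_x$ are independent real Brownian motions of variance $\eps^{-d}t$.
For $z=a+ib$ the equation reads
\[
 da=(\Delta a+a^2-b^2+\re f)\,dt+\sqrt2\,dW,
 \qquad
 \dot b=\Delta b+2ab+\im f.
\]
Put $(\phi,\varphi)=\eps^d\sum_x\phi_x\varphi_x$, and write $\phi(\varphi)=(\phi,\varphi)$.
Then \eqref{eq} is the Langevin equation of the cubic action
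\[
 S_f(\phi)=\tfrac12(\phi,-\Delta\phi)-\tfrac13(\phi^2,\phi)-(f,\phi).
\]
This action is unbounded below on real fields, and real solutions of \eqref{eq} blow up.
Following Langer's treatment of metastable states \cite{Langer}, one bends the contour of integration.
Let $\Gamma$ run from $-\infty$ to $0$ and then from $0$ to $e^{i\pi/3}\infty$, so that $\phi^3=-|\phi|^3$ on $\Gamma$.
For a polynomial $F$ set
\[
 I_f(F)=\int_{\Gamma^\Lambda}F(\phi)e^{-S_f(\phi)}d\phi,
 \qquad Z(f)=I_f(1),
 \qquad \la F\ra_f=\frac{I_f(F)}{Z(f)}.
\]
The weight is complex, so it is not clear a priori that $Z(f)\ne0$.

Two old problems meet in this model.
The first goes back to Parisi \cite{Parisi} and Klauder \cite{Klauder}, who proposed to compute complex path integrals as long time averages of the complexified Langevin equation.
The method can converge to a wrong value \cite{AY}.
Its general justification assumes that the process reaches equilibrium and that certain boundary terms vanish \cite{ASS,Seiler}.
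We know of no interacting field theory with a complex weight for which these assumptions have been proved at all couplings.
The second problem is to construct the cubic field beyond perturbation theory, in the continuum and in infinite volume, when $d\ge2$.
We solve the first problem for \eqref{eq}, and the second for $d=2,3$ in the sense of Theorem \ref{thmC}.

Let $\HH$ be the open upper half plane.
The ODE $\dot z=z^2$ blows up only on the positive real axis, and its orbits in $\HH$ are bounded.
For the deterministic equation $z_t=z_{xx}+z^2$ on $\R$, Guo, Ninomiya, Shimojo and Yanagida \cite{Guo} proved global existence when $a<Ab$ initially for some constant $A$.
Harada localized this mechanism.

\begin{thm}[\cite{Harada}]\label{thmH}
Let $z=a+ib$ solve $z_t=z_{xx}+z^2$ on $\R\times(0,T)$, and let $(T-t)\|z(t)\|_{L^\infty}$ be bounded.
If $b$ has a strict sign near $(x_0,T)$, then $x_0$ is not a blow-up point.
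\end{thm}

His proof uses the linear equation for $b$ and a maximum principle for the quotient $a/b$.
We take over this idea.
A real noise does not enter the equation for $b$, so it cannot change the sign of $b$.
Moreover, when $\im f>0$, a suitable function of the form $b\,\psi(a/b)$ is a subsolution with superlinear damping.
This leads to our first theorem.

\begin{thm}\label{thmA}
Let $f\in\HH^\Lambda$.
For every initial value in $\overline\HH{}^\Lambda$ the solution of \eqref{eq} is global.
There is a unique invariant probability measure $\nu$ on $\overline\HH{}^\Lambda$.
It is carried by $\HH^\Lambda$ and has all moments.
Furthermore $Z(f)\ne0$, and for every such initial value and every polynomial $F$
\[
 \lim_{t\to\infty}\E F(z(t))=\int F\,d\nu=\la F\ra_f.
\]
\end{thm}

Thus the complex weight is represented by a probability measure, which we can estimate.
Let $\sigma_\Lambda$ be the variance at one site of the Gaussian field with covariance $(1-\Delta)^{-1}$.
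Let $|x|$ be the periodic maximum norm, and put $\|\varphi\|_*=\sup_x(1+|x|)^{3d+3}|\varphi(x)|$.
We call a constant \emph{uniform} if it is independent of $L$ and, when $d\le3$, also of $\eps$.

\begin{thm}\label{thmB}
Let $d\ge1$.
\begin{enumerate}[\rm(i)]
\item $Z(f)\ne0$ for all $f\in\overline\HH{}^\Lambda$, in particular for all real $f$.
\item For all $k$ and $R$ there is a uniform constant $C$ such that, if $c\in\overline\HH{}^\Lambda$ and $\max_x|c_x|\le R$, then
\[
 \big|\la\phi(\varphi_1)\cdots\phi(\varphi_k)\ra_{c-\sigma_\Lambda}\big|\le C\|\varphi_1\|_*\cdots\|\varphi_k\|_*.
\]
\item Fix $\eps$ and a polynomial $F$ in finitely many sites.
For a constant source $f\in\HH$, the value $\la F\ra_f$ converges as $L\to\infty$, and the limit is holomorphic in $f$.
\end{enumerate}
\end{thm}

Part (ii) allows us to remove both cutoffs, with the Wick constant $\sigma_\Lambda$ as the only counterterm.
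For $d\le3$, a real mass term and a positive coupling constant are absorbed by a real shift of $\phi$ and a change of the unit of length.
So the next theorem covers all couplings.

\begin{thm}\label{thmC}
Let $d\in\{2,3\}$, and let $\Lambda_n$ be lattices with $\eps_n\to0$ and $L_n\to\infty$.
Along a subsequence, the limits
\[
 G_k(c;\varphi_1,\dots,\varphi_k)=\lim_{n\to\infty}\la\phi(\varphi_1)\cdots\phi(\varphi_k)\ra_{c-\sigma_{\Lambda_n}}
\]
exist for all $k$ and all $\varphi_j\in C_c^\infty(\R^d)$, locally uniformly in the constant $c\in\HH$.
Let $U_k$ denote their cumulants.
For every $c\in\HH$ the following statements hold.
\begin{enumerate}[\rm(i)]
\item The $G_k$ are symmetric, translation invariant tempered distributions, holomorphic in $c$.
\item $|U_k(c;\varphi_1,\dots,\varphi_k)|\le C(k,c)\|\varphi_1\|_{L^1}\prod_{j\ge2}\|\varphi_j\|_{L^\infty}$.
Also $U_k\to0$ when a nonempty proper subset of the test functions is translated to infinity.
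\item Let $\varphi\ge0$, $\int\varphi=1$ and $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$.
Then
\[
 U_2(c;\varphi_\delta,\varphi_\delta)\big/\big(\varphi_\delta,(1-\Delta)^{-1}\varphi_\delta\big)_{L^2(\R^d)}\to1\qquad(\delta\to0).
\]
\item The limit is not Gaussian: $U_k(c;\cdot)\ne0$ for infinitely many $k$.
\end{enumerate}
For almost every real $c$, all $G_k$ have nontangential boundary values at $c$.
These are again translation invariant, tempered and not Gaussian.
\end{thm}

The boundary values give a cubic field with real mass and real coupling.
We do not prove that the continuum limit is independent of the subsequence or invariant under rotations.
Dimensions four and five need a mass counterterm and are not covered by Theorem \ref{thmC}.
The correlation functions are complex, and no reflection positivity is claimed.

For a single site, \eqref{eq} is the Riccati diffusion of the white noise Schr\"odinger operator, and its relation to Airy integrals is classical \cite{Halperin}.
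For $d=1$ the cubic oscillator has been treated by complex dilation \cite{CGM}.
For $d=2,3$ the real equation can be solved locally in time \cite{DD,EJS}.
Real cubic measures have been built on a torus by taming the $L^2$ norm.
For $d=3$ they cease to exist at large coupling \cite{OOT}, and for $d=2$ their infinite volume limit is trivial \cite{SS}.

Several of our tools have precedents.
Invariant regions for complex Langevin equations in one variable appear in \cite{AGS}, and Lyapunov functions for $\dot z=z^2$ with noise in \cite{HM}.
Lemma \ref{lemcon} is a version of the hyperbolic contraction used for Green functions in \cite{FHS}.
Lemma \ref{lemint} makes the interpolation argument of \cite{ASS} rigorous, on a contour inside $\HH$.
The subtraction of the Gaussian part is that of \cite{DD}, and the use of damping to construct a field follows \cite{MW,GH}.
The complex shift of the noise in Section \ref{secB} is modelled on the shift of a random potential in \cite{CFS}.

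\section{Preliminary}
\subsection{The lattice heat equation}
We write $\E$ for the expectation over the noise and $\|\cdot\|_k$ for the corresponding $L^k$ norm.
Let $\beta$ be the random walk with generator $\Delta$, let $\EE_x$ be its expectation when $\beta_0=x$, and let $\eps^dp_s(y-x)$ be its transition probability.
Fourier series give $p_s(x)\le\min\{\eps^{-d},C(L^{-1}+s^{-1/2})^d\}$.
Hence
\begin{equation}\label{ker}
 p_s(x)\le C(1+s^{-3/2})
\end{equation}
with a uniform constant.
This is the only place where the restriction $d\le3$ enters.

If $u,V,H$ are real and $\dot u\le\Delta u+Vu+H$ on $[t-T,t]$, the Feynman--Kac formula gives
\begin{equation}\label{FK}
 u(x,t)\le\EE_x\Big[e^{J_T}u(\beta_T,t-T)+\int_0^Te^{J_s}H(\beta_s,t-s)\,ds\Big],
\end{equation}
where $J_s=\int_0^sV(\beta_r,t-r)\,dr$.
Equality holds for solutions.
Since a convex function lies above its tangent planes, a convex $C^1$ function $\Psi$ satisfies
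\begin{equation}\label{kato}
 \Psi'(w_x)[(\Delta w)_x]\le(\Delta\Psi(w))_x,
\end{equation}
where $\Psi'$ is the real differential.

\subsection{Boundedness of solutions in the upper half plane}
For $w=a+ib\in\HH$ and $\gamma=a/b$ define
\[
 \Psi(w)=b\,\psi(\gamma),\qquad\psi(\gamma)=(1+\gamma)_+^3+\sqrt{1+\gamma^2}.
\]
Since $\psi$ is convex, so is $\Psi$.
It is also $C^1$ and homogeneous of degree one, and $\Psi(w)\ge|w|$.

\begin{lem}\label{lemPsi}
There is an absolute constant $C_0$ such that, for $w,g\in\HH$ and $M\ge0$,
\[
 \Psi'(w)[w^2+g]\le-M\Psi(w)+C_0\frac{(M^2+|g|)^3}{(\im g)^2}.
\]
\end{lem}
\begin{proof}
We have $\pa_a\Psi=\psi'$, $\pa_b\Psi=\psi-\gamma\psi'$ and $w^2=b^2(\gamma^2-1+2i\gamma)$.
Therefore
\[
 b^{-2}\Psi'(w)[w^2]=2\gamma\psi-(1+\gamma^2)\psi'
 =-(1+\gamma)_+^2\big((\gamma-1)^2+2\big)+\gamma\sqrt{1+\gamma^2}.
\]
The right side is negative for every $\gamma$.
It behaves like $-\gamma^4$ at $+\infty$ and like $-\gamma^2$ at $-\infty$.
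Hence $\Psi'(w)[w^2]\le-\delta(|w|^2+b^2\gamma_+^4)$ for some $\delta>0$.
Next,
\[
 \pa_b\Psi=(1+\gamma)_+^2(1-2\gamma)+(1+\gamma^2)^{-1/2}\le2-2\gamma_+^3.
\]
Also $|\pa_a\Psi|\le C(1+\gamma_+^2)$ and $\Psi\le C(|w|+b\gamma_+^3)$.
By Young's inequality,
\[
 M\Psi\le\delta(|w|^2+b^2\gamma_+^4)+CM^2(1+\gamma_+^2).
\]
Adding these estimates, we obtain
\[
 \Psi'(w)[w^2+g]+M\Psi\le C(M^2+|g|)(1+\gamma_+^2)-2(\im g)\gamma_+^3.
\]
Maximize the right side over $\gamma_+\ge0$ and use $\im g\le M^2+|g|$.
\end{proof}

\begin{lem}\label{lemsub}
Let $V$ be real valued and $g$ be $\HH$-valued, both continuous on $\Lambda\times[t_0,t_1]$.
If $w(t_0)\in\overline\HH{}^\Lambda$, the solution of
\begin{equation}\label{weq}
 \dot w=\Delta w+w^2+Vw+g
\end{equation}
exists on $[t_0,t_1]$ and lies in $\HH^\Lambda$ for $t>t_0$.
For any function $M(x,t)\ge0$, the function $\Psi=\Psi(w)$ satisfies
\begin{equation}\label{sub}
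 \dot\Psi\le\Delta\Psi+(V-M)\Psi+C_0\frac{(M^2+|g|)^3}{(\im g)^2}.
\end{equation}
\end{lem}
\begin{proof}
The imaginary part solves $\dot b=\Delta b+(2a+V)b+\im g$, so it is positive for $t>t_0$ while the solution exists.
Inequality \eqref{sub} follows from \eqref{kato}, the identity $\Psi'(w)[w]=\Psi(w)$ and Lemma \ref{lemPsi}.
With $M=0$ it shows that $\Psi$, and hence $|w|$, cannot blow up.
\end{proof}

\section{Convergence on a finite lattice}
Here we prove Theorem \ref{thmA}.
In this section constants may depend on $\Lambda$ and $f\in\HH^\Lambda$.
We put $\eta=\min_x\im f_x$ and $|z|=\max_x|z_x|$.
The variables
\[
 K_s=1+\sup_{s\le t\le s+2}|W(t)-W(s)|
\]
are identically distributed and have all moments.

\begin{lem}\label{lemdown}
Solutions of \eqref{eq} starting in $\overline\HH{}^\Lambda$ are global and enter $\HH^\Lambda$ at once.
For $s\ge0$ and $0<\tau\le2$,
\[
 |z(s+\tau)|\le C(K_s^5+\tau^{-5}).
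\]
If $\im z_x(s)\ge1/2$ for all $x$, then also $|z(s+\tau)|\le C(K_s^5+|z(s)|^3)$.
\end{lem}
\begin{proof}
Put $B(t)=\sqrt2\,(W(t)-W(s))$.
Then $w=z-B$ solves \eqref{weq} with $V=2B$ and $g=f+B^2+\Delta B$, and Lemma \ref{lemsub} applies.
On $[s,s+2]$ we have $V\le3K_s$, $|g|\le CK_s^2$ and $\im g\ge\eta$.
Let $y=\max_x\Psi(w_x)$, and take $M=3K_s+\delta y^{1/5}$ in \eqref{sub}.
For small $\delta>0$ we get, almost everywhere,
\[
 \dot y\le-\delta y^{6/5}+C\delta^6y^{6/5}+CK_s^6\le-\tfrac\delta2y^{6/5}+CK_s^6.
\]
Hence $y(s+\tau)\le C(K_s^5+\tau^{-5})$ and $y(s+\tau)\le\max\{y(s),CK_s^5\}$.
Finally, $\Psi(w)\le C|w|^3$ when $\im w\ge1/2$.
\end{proof}

\begin{lem}\label{lemcon}
Let $z_j=a_j+ib_j$ $(j=1,2)$ be two such solutions with the same noise.
Put $q_x=|z_{1,x}-z_{2,x}|$ and $\bar b=\sqrt{b_1b_2}$.
Then, for almost every $t>0$,
\begin{equation}\label{pair}
 \dot q\le\Delta q+(a_1+a_2)q,
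 \qquad
 \pa_t\bar b\ge\Delta\bar b+(a_1+a_2)\bar b+\eta.
\end{equation}
Moreover $z_1(t)-z_2(t)\to0$ in probability as $t\to\infty$.
\end{lem}
\begin{proof}
The difference $D=z_1-z_2$ solves $\dot D=\Delta D+(z_1+z_2)D$, and convexity of the modulus gives the first inequality.
The geometric mean is concave, and the sum of its two partial derivatives is at least one.
So the equations for $b_1,b_2$ and \eqref{kato} give the second inequality.

Let $\rho=\max_xq_x/\bar b_x$.
At a maximizing site $\Delta q\le\rho\Delta\bar b$, so \eqref{pair} yields
\[
 \dot\rho\le-\eta\rho/\max_x\bar b_x.
\]
By Lemma \ref{lemdown}, $\bar b\le CK_{2j}^5$ on $[2j+1,2j+2]$.
Hence $\rho$ is nonincreasing and
\[
 \rho(2n)\le\rho(1)\exp\Big(-C^{-1}\sum_{j<n}K_{2j}^{-5}\Big).
\]
The $K_{2j}$ are independent, so $\rho\to0$ almost surely.
Since $q(t)\le C\rho(t)K_{t-1}^5$ for $t\ge1$, the claim follows.
\end{proof}

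Let $P_tF(z_0)=\E F(z(t))$, where $z(0)=z_0$.
On holomorphic functions the generator of \eqref{eq} is
\[
 \mathcal L=\sum_x\big(\eps^{-d}\pa_x^2+(\Delta z+z^2+f)_x\pa_x\big)
 =\eps^{-d}e^{S_f}\sum_x\pa_x\big(e^{-S_f}\pa_x\,\cdot\,\big),
\]
where $\pa_x=\pa/\pa z_x$.
Put $\Gamma_1=\Gamma+i$.
This contour lies in $\{\im z\ge1\}$, and $|e^{-S_f}|\le Ce^{-|z|^3/C}$ on $\Gamma_1^\Lambda$.

\begin{lem}\label{lemint}
For every polynomial $F$ and every $t\ge0$,
\[
 I_f(F)=\int_{\Gamma_1^\Lambda}P_tF(z)\,e^{-S_f(z)}dz.
\]
\end{lem}
\begin{proof}
For $t=0$ this is Cauchy's theorem.
By Lemma \ref{lemdown}, $P_tF$ is bounded on $\overline\HH{}^\Lambda$ for each $t>0$.
On $\{\min_x\im z_x\ge1/2\}$ it is bounded by a polynomial in $|z|$, uniformly in $t\ge0$.
Each path of the solution depends holomorphically on the initial value, so $P_tF$ is holomorphic on $\HH^\Lambda$.
By Cauchy's estimates, its first and second derivatives are polynomially bounded on $\Gamma_1^\Lambda$.

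It\^o's formula gives $\pa_tP_tF=P_t\mathcal LF$, and $\mathcal LF$ is again a polynomial.
Fix $t>0$ and $z_0\in\HH^\Lambda$.
The function $P_tF$ is bounded, and it is smooth near $z_0$.
The solution leaves a fixed ball around $z_0$ before time $s$ with probability $o(s)$.
Hence $s^{-1}(P_sP_tF-P_tF)\to\mathcal LP_tF$ at $z_0$ as $s\downarrow0$.
The Markov property now gives $\pa_tP_tF=\mathcal LP_tF$.
Consequently
\[
 \frac d{dt}\int_{\Gamma_1^\Lambda}P_tF\,e^{-S_f}dz
 =\eps^{-d}\sum_x\int_{\Gamma_1^\Lambda}\pa_x\big(e^{-S_f}\pa_xP_tF\big)dz=0.
\]
The integral is continuous at $t=0$ by dominated convergence.
\end{proof}

\begin{lem}\label{lemnon}
For every complex source $f$ there is a polynomial $F$ with $I_f(F)\ne0$.
\end{lem}
\begin{proof}
Let $F_N$ be the $N$th partial sum of the exponential series of $\frac12(\phi,-\Delta\phi)-(f,\phi)$.
Then $|F_N|\le e^{C(1+|\phi|^2)}$, and dominated convergence gives
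\[
 \lim_{N\to\infty}I_f(F_N)=\Big((1+e^{i\pi/3})\int_0^\infty e^{-\eps^dr^3/3}dr\Big)^{|\Lambda|}\ne0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmA}}]
Solutions depend continuously on the initial value in $\overline\HH{}^\Lambda$, and their laws for $t\ge1$ are tight by Lemma \ref{lemdown}.
The Krylov--Bogoliubov theorem therefore provides an invariant measure $\nu$.
By the same lemma, $\nu$ is carried by $\HH^\Lambda$ and has all moments.

Apply Lemma \ref{lemcon} with $z_2$ stationary.
Together with the moment bounds, it shows that $P_tF(z_0)\to\int F\,d\nu$ for every $z_0$ and every continuous $F$ of polynomial growth.
In particular $\nu$ is unique.
Letting $t\to\infty$ in Lemma \ref{lemint}, we obtain
\[
 I_f(F)=Z(f)\int F\,d\nu
\]
for every polynomial $F$.
Lemma \ref{lemnon} now shows that $Z(f)\ne0$.
\end{proof}

\section{Estimates independent of the lattice}\label{secB}
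Our aim is now Theorem \ref{thmB}.
Unless stated otherwise, constants in this section are uniform.

Let $X$ be the stationary solution of $dX=(\Delta-1)X\,dt+\sqrt2\,dW$.
It is a real centred Gaussian field with covariance
\[
 \mathcal C(x,t)=\E X(x,t)X(0,0)=\int_{|t|}^\infty e^{-r}p_r(x)\,dr,
\]
and $\mathcal C(0,0)=\sigma_\Lambda$.
By \eqref{ker},
\begin{equation}\label{cov}
 0\le\mathcal C(x,t)\le\chi(t):=Ce^{-|t|}(1+|t|^{-1/2}).
\end{equation}
Put $\kappa=4\int_\R\chi$.
For a fixed path $\beta$ and a fixed time $t$, let $A_s=2\int_0^sX(\beta_r,t-r)\,dr$.
This is a centred Gaussian variable.
By \eqref{cov}, for every space-time point $P$,
\begin{equation}\label{var}
 \E A_s^2\le\kappa s,\qquad0\le\E A_sX(P)\le\kappa/2.
\end{equation}

\subsection{A linear problem}
Write ${:}X^2{:}=X^2-\sigma_\Lambda$ and $Q(X)={:}X^2{:}+X$.
For $T,M>0$ let $Y$ be the real solution of
\[
 \dot Y=\Delta Y+(2X-M)Y+Q(X),\qquad Y(-T)=0.
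\]

\begin{lem}\label{lemY}
If $k$ is even and $M\ge1+k\kappa/2$, then $\|Y(x,t)\|_k\le C_k$ for all $x$, $T$ and $t\ge-T$.
\end{lem}
\begin{proof}
By \eqref{FK},
\[
 Y(x,t)=\int_0^{t+T}e^{-Ms}\EE_x\big[e^{A_s}Q(X(\beta_s,t-s))\big]ds.
\]
We write $Y^k$ as an integral over times $s_1,\dots,s_k$ and independent walks $\beta^1,\dots,\beta^k$, and we fix these for the moment.
Let $P_j=(\beta^j_{s_j},t-s_j)$, and let $A$ be the sum of the $k$ variables $A_{s_j}$.
By \eqref{var}, we have $\E A^2\le k\kappa\sum_js_j$, and $\ell_j=\E AX(P_j)$ lies in $[0,k\kappa/2]$.
The Gaussian shift formula gives
\[
 \E\Big[e^A\prod_jQ(X(P_j))\Big]
 =e^{\E A^2/2}\,\E\prod_j\big({:}X(P_j)^2{:}+(2\ell_j+1)X(P_j)+\ell_j^2+\ell_j\big).
\]
By Wick's theorem, the last expectation is a polynomial with nonnegative coefficients in the $\ell_j$ and the covariances $\mathcal C(P_i-P_j)\ge0$.
It is therefore nonnegative, and it is at most $\E\prod_j\tilde Q(X(P_j))$, where
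\[
 \tilde Q(X)={:}X^2{:}+DX+D,\qquad D=(1+k\kappa)^2.
\]
Since $M-k\kappa/2\ge1$, it follows that
\[
 \E Y(x,t)^k\le\E\tilde Y^k,
 \qquad
 \tilde Y=\int_0^\infty e^{-s}\EE_x\tilde Q(X(\beta_s,t-s))\,ds.
\]
The variable $\tilde Y$ is a Gaussian polynomial of degree two, so $\|\tilde Y\|_k\le C_k\|\tilde Y\|_2$ by hypercontractivity \cite[Chapter 5]{Janson}.

Let $\beta,\beta'$ be independent walks from $x$, and abbreviate $\mathcal C=\mathcal C(\beta_s-\beta'_{s'},s-s')$.
Then
\[
 \E\tilde Y^2=\int_0^\infty\!\!\int_0^\infty e^{-s-s'}\EE\big[2\mathcal C^2+D^2\mathcal C+D^2\big]ds\,ds'.
\]
We have $\mathcal C\le\chi(s-s')$, while \eqref{ker} gives
\[
 \EE\,\mathcal C=\int_{|s-s'|}^\infty e^{-r}p_{r+s+s'}(0)\,dr\le C\big(1+(s+s')^{-1/2}\big).
\]
The function $e^{-s-s'}(1+|s-s'|^{-1/2})(1+(s+s')^{-1/2})$ is integrable on the quadrant, which proves the lemma.
\end{proof}

\subsection{The nonlinear problem}
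Let $c:\Lambda\times[-T,0]\to\HH$ be continuous and deterministic.
We denote by $z$ the solution of \eqref{eq} on $[-T,0]$ with
\begin{equation}\label{start}
 f=c-\sigma_\Lambda,\qquad z(-T)=X(-T)+i.
\end{equation}
If $c$ does not depend on $t$, the proof of Theorem \ref{thmA} and bounded convergence give
\begin{equation}\label{lim}
 \lim_{T\to\infty}\E F(z(0))=\int F\,d\nu
\end{equation}
for continuous $F$ of polynomial growth.

\begin{pro}\label{pro}
Let $\lambda:\Lambda\to[0,\infty)$ be any function, and put $h=(1+\lambda^2+|c|)^3/(\im c)^2$.
For every integer $k\ge1$,
\[
 \|z(x,0)-X(x,0)\|_k\le C_k+C_k\int_0^Te^{-s}\,\EE_x\Big[e^{-\int_0^s\lambda(\beta_r)dr}h(\beta_s,-s)\Big]ds,
\]
where $C_k$ is independent of $c$, $\lambda$ and $T$.
\end{pro}
\begin{proof}
Take $M=1+6k\kappa$, so that $\|Y\|_{12k}\le C_k$ by Lemma \ref{lemY}.
The function $w=z-X-Y$ satisfies $w(-T)=i$ and
\[
 \dot w=\Delta w+w^2+2(X+Y)w+g,\qquad g=c+Y^2+MY.
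\]
Since $Y$ is real, $\im g=\im c$.
We use \eqref{sub} with $M+2|Y|+\lambda$ in place of $M$.
This gives
\[
 \dot\Psi\le\Delta\Psi+(2X-M-\lambda)\Psi+H,
 \qquad H=C_k\frac{(1+Y^2+\lambda^2+|c|)^3}{(\im c)^2}.
\]
Here $\|H\|_{2k}\le C_kh$ at every point.
Since $\Psi(i)=2$, formula \eqref{FK} yields
\[
 \Psi(x,0)\le\EE_x\Big[2e^{A_T-MT}+\int_0^Te^{A_s-Ms}e^{-\int_0^s\lambda(\beta_r)dr}H(\beta_s,-s)\,ds\Big].
\]
By \eqref{var}, $\|e^{A_s-Ms}\|_{2k}\le e^{(k\kappa-M)s}\le e^{-s}$.
Now apply the Minkowski and H\"older inequalities, and use $|z-X|\le|Y|+\Psi$.
\end{proof}

Taking $\lambda=0$, we see that if $|c|\le R$ and $\im c\ge\eta>0$, then
\begin{equation}\label{bulk}
 \|z(x,0)-X(x,0)\|_k\le C(k,R,\eta).
\end{equation}
The next lemma removes the dependence on $\eta$ for holomorphic observables.

\begin{lem}\label{lemshift}
The estimate in Theorem {\rm\ref{thmB}(ii)} holds for $c\in\HH^\Lambda$.
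\end{lem}
\begin{proof}
Let $\theta(x,t)=(1+|x|+|t|)^{-d-1}$ and $F(\phi)=\prod_j\phi(\varphi_j)$.
Let $z^\zeta$ be the solution defined by \eqref{start} with $c+\zeta\theta$ in place of $c$.
The Gaussian variable $\mathcal W=\int_{-T}^0(\theta,dW)$ has variance $v=\int_{-T}^0(\theta,\theta)\,dt\le C$.
For real $\zeta$, adding $\zeta\theta$ to the source amounts to a shift of the noise after time $-T$.
The Cameron--Martin formula gives
\begin{equation}\label{CM}
 \E F(z^0(0))=\E\Big[F(z^\zeta(0))\exp\Big(-\frac{\zeta\mathcal W}{\sqrt2}-\frac{\zeta^2v}4\Big)\Big].
\end{equation}
Each path of $z^\zeta$ is holomorphic in $\zeta$ on the half plane $\im\zeta>-\min_x\im c_x$.
By \eqref{bulk}, its moments are locally bounded there.
So the right side of \eqref{CM} is holomorphic, and \eqref{CM} holds at $\zeta=i$.
At this point the exponential has modulus $e^{v/4}$, whence
\[
 |\E F(z^0(0))|\le C\prod_j\|(z^i(0),\varphi_j)\|_k.
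\]

We have $|c+i\theta|\le R+1$ and $\im(c+i\theta)\ge\theta$.
Moreover $\EE_x\theta(\beta_s,-s)^{-2}\le C(1+|x|+s)^{2d+2}$.
Proposition \ref{pro} with $\lambda=0$ gives
\[
 \|z^i(x,0)-X(x,0)\|_k\le C(k,R)(1+|x|)^{2d+2}.
\]
The variance of $(X(0),\varphi_j)$ is at most $(|\varphi_j|,|\varphi_j|)$.
Hence $\|(z^i(0),\varphi_j)\|_k\le C\|\varphi_j\|_*$.
Let $T\to\infty$ and use \eqref{lim} and Theorem \ref{thmA}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\begin{proof}
Let $f\in\overline\HH{}^\Lambda$ and let $F$ be a polynomial.
By Lemma \ref{lemshift}, $\la F\ra_{f+i\eta}$ stays bounded as $\eta\downarrow0$.
If $Z(f)=0$, then
\[
 I_f(F)=\lim_{\eta\downarrow0}\la F\ra_{f+i\eta}Z(f+i\eta)=0
\]
for every $F$, contrary to Lemma \ref{lemnon}.
This proves (i), and (ii) follows from Lemma \ref{lemshift} by continuity.

For (iii), constants may depend on $\eps$, $f$ and $F$.
Let $L\le L'$, with $L$ large.
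Take stationary solutions $z_1,z_2$ on the two lattices, started at time $-L-1$ and driven by the same noise on the box $\mathcal B=\{|x|\le L/4\}$.
By \eqref{lim} and \eqref{bulk}, all moments of $z_j(x,t)$ are bounded independently of $L$ and $L'$.
Integrating \eqref{eq}, we get the same for the supremum over a unit time interval.
Hence the event
\[
 |z_1|,\,|z_2|\le L^{1/2}\quad\text{on }\mathcal B\times[-L-1,0]
\]
fails with probability $O(L^{-N})$ for every $N$.

We work on this event.
In $\mathcal B$ we have $\dot b_j\ge-CL^{1/2}b_j+\im f$, so $b_j\ge C^{-1}L^{-1/2}$ for $t\ge-L$.
In the notation of Lemma \ref{lemcon}, this gives $q\le CL\bar b$ on $\mathcal B\times[-L,0]$.
Put $\omega=\alpha(|x|-t)$ with $\alpha=\delta L^{-1/2}$.
At the sites whose neighbours all lie in $\mathcal B$, the inequalities \eqref{pair} hold.
For small $\delta$ they give
\[
 (\pa_t-\Delta-a_1-a_2)(e^\omega\bar b)\ge e^\omega(\im f-C\alpha L^{1/2})\ge0.
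\]
At the other sites of $\mathcal B$, and at $t=-L$, we have $\omega\ge\alpha(L/4-1)$.
The comparison principle yields
\[
 q\le CL\,e^{\omega-\alpha(L/4-1)}\,\bar b\quad\text{on }\mathcal B\times[-L,0].
\]
At a fixed site and $t=0$, the right side is $O(L^{-N})$.
By the moment bounds, the two values of $\la F\ra_f$ differ by $O(L^{-N})$.
So they converge, and the limit is holomorphic by (ii) and Vitali's theorem.
\end{proof}

\section{The continuum limit}
It remains to prove Theorem \ref{thmC}, so we assume $d\in\{2,3\}$.
For large $n$, a test function restricts to a function on $\Lambda_n$.
The lattice cumulants are derivatives of the mean with respect to the source:
\begin{equation}\label{cum}
 U_k^{\Lambda}(c;\varphi_1,\dots,\varphi_k)
 =\pa_{\zeta_2}\cdots\pa_{\zeta_k}\la\phi(\varphi_1)\ra_{c-\sigma_\Lambda+\zeta_2\varphi_2+\dots+\zeta_k\varphi_k}\Big|_{\zeta=0}.
\end{equation}
A Gaussian field responds linearly to a source.
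We show that our field responds sublinearly.

\begin{lem}\label{lemsqrt}
Let $c\in\HH$ and $0\le\varphi\in C_c^\infty(\R^d)$.
There is a constant $C$, independent of $n$, such that
\[
 \big|\la\phi(\varphi)\ra_{c-\sigma_{\Lambda_n}+i\tau\varphi}\big|\le C(1+\sqrt\tau)\qquad(\tau\ge0).
\]
\end{lem}
\begin{proof}
Apply Proposition \ref{pro} with the source $c+i\tau\varphi$ and $\lambda=\sqrt{\tau\varphi}$.
Then $h\le C(1+\tau\varphi)\le C(1+\sqrt\tau\,\lambda)$.
For every path,
\[
 \int_0^T\lambda(\beta_s)\,e^{-\int_0^s\lambda(\beta_r)dr}ds\le1.
\]
Hence $|\E z(x,0)|\le\|z(x,0)-X(x,0)\|_1\le C(1+\sqrt\tau)$.
Let $T\to\infty$ and sum against $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmC}}]
The lattice correlation functions are holomorphic in $c\in\HH$ and satisfy Theorem \ref{thmB}(ii).
The space $C_c^\infty$ is separable in the norm $\|\cdot\|_*$.
Montel's theorem and a diagonal argument give a convergent subsequence, with
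\begin{equation}\label{Gk}
 |G_k(c;\varphi_1,\dots,\varphi_k)|\le C(k,R)\prod_j\|\varphi_j\|_*\qquad(c\in\HH,\ |c|\le R).
\end{equation}
By the kernel theorem, the $G_k$ are tempered distributions.
Every translation is a limit of lattice translations, so Theorem \ref{thmB}(ii) also gives translation invariance.
This proves (i).

Next let $|\zeta_j|\le\im c/(2k\|\varphi_j\|_{L^\infty})$.
Then the source in \eqref{cum} has imaginary part at least $\im c/2$.
By \eqref{lim} and \eqref{bulk}, the mean in \eqref{cum} is bounded by $C(c)\,\eps^d\sum_x|\varphi_1(x)|$.
Cauchy's estimates give the inequality in (ii).

For the cluster property, suppose that $\varphi_{m+1},\dots,\varphi_k$ are translated, where $1\le m<k$.
Take vectors $y_1,\dots,y_N$ so far apart that the translates of each function have disjoint supports.
Replace $\varphi_j$, for $j>m$, by $\sum_lu_{jl}\varphi_j(\cdot-y_l)$.
Here the $u_{jl}$ with $j<k$ are independent and uniform on the unit circle, and $u_{kl}=\alpha_l\prod_{m<j<k}\overline{u_{jl}}$ with $|\alpha_l|=1$.
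Averaging over the $u_{jl}$ leaves only the terms in which all these functions are translated by the same $y_l$.
Choosing the $\alpha_l$ suitably, we obtain
\[
 \sum_{l=1}^N\big|U_k(c;\varphi_1,\dots,\varphi_m,\varphi_{m+1}(\cdot-y_l),\dots,\varphi_k(\cdot-y_l))\big|\le C,
\]
with $C$ independent of $N$.
Thus $U_k\to0$ at infinity, and (ii) is proved.

For (iii), put $g_\delta=(\varphi_\delta,(1-\Delta)^{-1}\varphi_\delta)_{L^2(\R^d)}$.
This is the limit of the variance of $(X(0),\varphi_\delta)$ as $n\to\infty$, and $g_\delta\to\infty$ as $\delta\to0$ because $d\ge2$.
By \eqref{bulk},
\[
 \|(z(0)-X(0),\varphi_\delta)\|_2\le C(c)\,\eps_n^d\sum_x\varphi_\delta(x).
\]
Letting $T\to\infty$ and then $n\to\infty$, we find
\[
 |U_2(c;\varphi_\delta,\varphi_\delta)-g_\delta|\le C(c)\big(1+g_\delta^{1/2}\big),
\]
which gives (iii).

For (iv), use (iii) to choose $\varphi\ge0$ with $U_2(c;\varphi,\varphi)\ne0$.
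The functions $u_n(\zeta)=\la\phi(\varphi)\ra_{c-\sigma_{\Lambda_n}+\zeta\varphi}$ are holomorphic on the half plane $\im\zeta>-\im c/\|\varphi\|_{L^\infty}$.
By \eqref{bulk} they are locally bounded there, uniformly in $n$.
Their Taylor coefficients at $0$ converge by \eqref{cum}.
So $u_n$ converges on the half plane to a holomorphic function $u$ with
\[
 u^{(k)}(0)=U_{k+1}(c;\varphi,\dots,\varphi).
\]
In particular $u'(0)\ne0$.
Lemma \ref{lemsqrt} gives $|u(i\tau)|\le C(1+\sqrt\tau)$, so $u$ is not a polynomial.
This proves (iv).

Finally, by \eqref{Gk} and Fatou's theorem, each $G_k(\cdot\,;\varphi_1,\dots,\varphi_k)$ has nontangential limits almost everywhere on $\R$.
By \eqref{Gk} and separability, one null set serves for all $k$ and all test functions.
The limits inherit \eqref{Gk} and translation invariance.
By (iv), some $U_k(\cdot\,;\varphi,\dots,\varphi)$ with $k\ge3$ is not identically zero.
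It is holomorphic on $\HH$ and bounded on bounded sets.
By the uniqueness theorem of F. and M. Riesz, its boundary values are nonzero almost everywhere.
Hence the boundary fields are not Gaussian.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} G. Aarts, P. Giudice, E. Seiler, Localised distributions and criteria for correctness in complex Langevin dynamics, Ann. Physics {\bf 337} (2013) 238--260.
\bibitem{ASS} G. Aarts, E. Seiler, I.-O. Stamatescu, Complex Langevin method: When can it be trusted?, Phys. Rev. D {\bf 81} (2010) 054508.
\bibitem{AY} J. Ambj{\o}rn, S.-K. Yang, Numerical problems in applying the Langevin equation to complex effective actions, Phys. Lett. B {\bf 165} (1985) 140--146.
\bibitem{CGM} E. Caliceti, S. Graffi, M. Maioli, Perturbation theory of odd anharmonic oscillators, Comm. Math. Phys. {\bf 75} (1980) 51--66.
\bibitem{CFS} F. Constantinescu, J. Fr\"ohlich, T. Spencer, Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice, J. Statist. Phys. {\bf 34} (1984) 571--596.
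\bibitem{DD} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. {\bf 31} (2003) 1900--1916.
\bibitem{EJS} W. E, A. Jentzen, H. Shen, Renormalized powers of Ornstein--Uhlenbeck processes and well-posedness of stochastic Ginzburg--Landau equations, Nonlinear Anal. {\bf 142} (2016) 152--193.
\bibitem{FHS} R. Froese, D. Hasler, W. Spitzer, Transfer matrices, hyperbolic geometry and absolutely continuous spectrum for some discrete Schr\"odinger operators on graphs, J. Funct. Anal. {\bf 230} (2006) 184--221.
\bibitem{GH} M. Gubinelli, M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, Comm. Math. Phys. {\bf 384} (2021) 1--75.
\bibitem{Guo} J.-S. Guo, H. Ninomiya, M. Shimojo, E. Yanagida, Convergence and blow-up of solutions for a complex-valued heat equation with a quadratic nonlinearity, Trans. Amer. Math. Soc. {\bf 365} (2013) 2447--2467.
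\bibitem{Halperin} B. I. Halperin, Green's functions for a particle in a one-dimensional random potential, Phys. Rev. {\bf 139} (1965) A104--A117.
\bibitem{Harada} J. Harada, Blow-up sets for a complex valued semilinear heat equation, arXiv preprint (December 2014).
\bibitem{HM} D. P. Herzog, J. C. Mattingly, Noise-induced stabilization of planar flows I, Electron. J. Probab. {\bf 20} (2015) no. 111.
\bibitem{Janson} S. Janson, Gaussian Hilbert Spaces, Cambridge University Press (1997).
\bibitem{Klauder} J. R. Klauder, Coherent-state Langevin equations for canonical quantum systems with applications to the quantized Hall effect, Phys. Rev. A {\bf 29} (1984) 2036--2047.
\bibitem{Langer} J. S. Langer, Theory of the condensation point, Ann. Physics {\bf 41} (1967) 108--157.
\bibitem{MW} J.-C. Mourrat, H. Weber, The dynamic $\Phi^4_3$ model comes down from infinity, Comm. Math. Phys. {\bf 356} (2017) 673--753.
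\bibitem{OOT} T. Oh, M. Okamoto, L. Tolomeo, Stochastic quantization of the $\Phi^3_3$-model, arXiv:2108.06777.
\bibitem{Parisi} G. Parisi, On complex probabilities, Phys. Lett. B {\bf 131} (1983) 393--395.
\bibitem{Seiler} E. Seiler, Status of complex Langevin, EPJ Web Conf. {\bf 175} (2018) 01019.
\bibitem{SS} K. Seong, P. Sosoe, Large deviations and free energy of Gibbs measure for the dynamical $\Phi^3$-model in infinite volume, arXiv preprint (2024).
\end{thebibliography}
\end{document}
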